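# CAYLEY SUBMANIFOLDS OF COMPACT SPIN(7)-MANIFOLDS

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

We prove that every compact riemannian 8-manifold with holonomy Spin(7) contains infinitely many closed immersed Cayley submanifolds, and that every rational 4-dimensional homology class is a multiple of the difference of two of them. This is the Cayley analogue of the Hodge Conjecture. Both statements follow from an approximation theorem, valid on any compact manifold with a parallel Cayley form: a smooth, closed, strictly positive current with rational homology class is a limit of normalized Cayley submanifolds representing multiples of that class.

**TABLE OF CONTENTS**

0. Introduction.
1. Cayley Planes.
2. Signed Cycles.
3. Almost Cayley Submanifolds.
4. Choosing the Necks.
5. The Linear Problem.
6. The Approximation Theorem.
7. Manifolds with Full Holonomy.

Appendix A: The Cayley Operator on a Lawlor Neck.

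## 0. Introduction.

A calibration $\phi$ distinguishes two kinds of minimal objects, the $\phi$-submanifolds and the $\phi$-positive currents [HL₁]. The currents form a convex cone and can be studied by linear methods. Harvey and Lawson built a potential theory for this purpose in [HL₂], and showed in [HL₃] that it is dual to the theory of positive currents. What remains is to return from currents to submanifolds. They raise this problem in [HL₃, §6] in the form of calibrated analogues of the Hodge Conjecture.

On a Kähler manifold with rational Kähler class, Kodaira's theorem supplies submanifolds as zero sets of holomorphic sections. Nothing of this kind is available for the Cayley calibration $\Phi$. When the holonomy is Spin(7), even the $\Phi$-pluriharmonic functions are constant [HL₂, Prop. 1.15]. The known closed Cayley submanifolds of such compact manifolds come from symmetries, or from complex geometry near a degenerate limit of the metric (see [J₁], [E]). To our knowledge, it was not known whether a general one contains a single closed Cayley submanifold.

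Let $X$ be a compact connected 8-manifold with a parallel Cayley form $\Phi$, and let $G(\Phi)$ be the bundle of Cayley planes. We call a current **smooth and strictly positive** if it has the form
$$T(\beta)=\int_{G(\Phi)}\beta(\xi)\,d\mu(\xi),$$
where $\mu$ has a smooth positive density. Our main result is the following.

**THEOREM 6.4.** *Let $T$ be a smooth, closed, strictly positive current whose homology class is rational. Then there are closed connected immersed Cayley submanifolds $L_k$ and positive integers $m_k$ such that $[L_k]=m_k[T]$ and $\frac1{m_k}L_k\to T$. The tangent planes of $L_k$ can be made to distribute according to any given $\mu$ as above.*

When the holonomy is exactly Spin(7), Hodge theory supplies such currents, and no hypothesis remains.

**THEOREM 7.2.** *Let $X$ be a compact 8-manifold with holonomy Spin(7).*

(a) *There is an open convex cone in $H_4(X;\mathbf R)$, containing the Poincaré dual of $\Phi$, in which every rational class has a multiple represented by a closed, connected, unobstructed, immersed Cayley submanifold.*

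(b) *Every class in $H_4(X;\mathbf Q)$ has the form $\frac1m([L]-[L'])$ with $L$ and $L'$ closed immersed Cayley submanifolds.*

(c) *There is a sequence of closed connected immersed Cayley submanifolds whose tangent planes become equidistributed in $G(\Phi)$.*

We do not obtain embedded submanifolds or bounds on the multiples. The method uses the fact that Cayley planes have half the ambient dimension, and we prove nothing about $G_2$-manifolds. The proof has two parts.

**ALMOST CAYLEY SUBMANIFOLDS.**

In §§2–3 we approximate $T$ by closed immersed submanifolds *all* of whose tangent planes are nearly Cayley. The Hahn–Banach Theorem first gives an approximation by a difference $P-N$ of such submanifolds with a common boundary. Strict positivity then lets us cut and reglue $P$ until it contains $N$, which is discarded.

This use of duality goes back to Sullivan [S], and the zigzags in Lemma 2.2 are related to the wrinkles of [EM]. Federer [Fe] approximated real cycles by normalized integral cycles of nearly the same mass. Burago–Ivanov [BI] and De Rosa–Lei–Young [DLY] approximately prescribed the distribution of tangent planes. These results allow a small set of arbitrary tangent planes, which we must exclude.

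**REMOVING THE ERROR.**

The deformation theory of Cayley submanifolds is obstructed in general [Mc], and we have no control over the geometry of the approximations. However, under great magnification they look like a cloud of flat Cayley planes with many double points. In §§4–6 we replace a selection of these by Lawlor necks and treat the neck sizes as unknowns.

The obstructions that survive are restrictions of ambient sections $H$ of a bundle of rank seven. They enter only through $\nabla H$, because $\Phi$ is parallel. Conversely they control all of $\nabla H$, because the free dimension of $\Phi$ is four [HL₂, §6]. This yields estimates independent of the number of sheets and necks.

Lawlor necks [La] were glued into special Lagrangian submanifolds by Butscher, Lee and Joyce [Bu], [Le], [J₂], and into Cayley submanifolds by Englebert [E]. Those constructions begin with an exactly calibrated object. The idea of removing obstructions by many gluings is familiar from [T] and [GHS]. Proposition 1.4 is modelled on the rigidity of tensegrity frameworks [RW].

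## 1. Cayley Planes.

All 4-manifolds below are oriented and immersed in $X$, and $\mathbf G$ denotes the bundle of oriented 4-planes. We use the following facts from [HL₁, Ch. IV], [Mc] and [J₁].

Let $\Lambda_7$ be the bundle associated with the vector representation of Spin(7). There is a parallel $\Lambda_7$-valued 4-form $\tau$ with
$$\Phi(\xi)^2+|\tau(\xi)|^2=1\qquad\text{for all }\xi\in\mathbf G.\tag{1.1}$$
The map $H\mapsto\tau_H=\langle H,\tau\rangle$ identifies $\Lambda_7$ with the summand $\Lambda^4_7=\mathfrak{so}(8)\cdot\Phi$ of $\Lambda^4$.

Each 3-plane lies in a unique Cayley plane. The Cayley planes in $\mathbf R^8$ form one Spin(7)-orbit, of codimension four. At a Cayley plane $\xi$ the differential of $\tau$ has rank four. We write $E_\xi\subset\Lambda_7$ for its image and $\pi_\xi$ for the orthogonal projection onto $E_\xi$. Every 4-plane in $\Lambda_7$ is some $E_\xi$, and the stabilizer of $\xi$ is transitive on the unit sphere of $E_\xi$.

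For a plane near $G(\Phi)$, we define $E$ and $\pi$ using the nearest Cayley plane. Taylor's formula gives
$$|\tau(\xi')-\pi_\xi\tau(\xi')|\le C\big(\operatorname{dist}(\xi,\xi')+|\tau(\xi)|\big)\,|\tau(\xi')|.\tag{1.2}$$

A unit vector $H\in\Lambda_7$ has stabilizer SU(4). It determines a structure $(J,\omega,\Omega)$ with $\Phi=\operatorname{Re}\Omega\pm\frac12\omega^2$ and $\tau_H=\operatorname{Im}\Omega$. The sign is a convention and plays no role. Changing $H$ to $-H$ changes $J$ to $-J$. We call the special Lagrangian planes of this structure **$H$-special**.

**LEMMA 1.1.** *On $\omega$-Lagrangian planes, $\tau=(\operatorname{Im}\Omega)H$. A Cayley plane $\xi$ is $H$-special if and only if $H\in E_\xi$.*

**Proof.** On a Lagrangian plane $|\Omega|=1$ and $\Phi=\operatorname{Re}\Omega$, so (1.1) gives $|\tau|=|\langle H,\tau\rangle|$. This proves the first statement. Varying the phase of an $H$-special plane $\xi$ then shows that $H\in E_\xi$. The converse follows because the pairs $(\xi,H)$ with $H$ a unit vector in $E_\xi$ form a single orbit. ∎

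### The Cayley Operator

Suppose the tangent planes of $L$ are nearly Cayley, and let $V$ be a normal field. Pull $\tau$ back by $\exp V$, transport its values back to $L$ along the normal geodesics, and divide by the volume form of $L$. Call the result $\hat\tau(V)$, and set
$$F(V)=\pi\hat\tau(V)\in\Gamma(E),\qquad I_V(H)=\int_L(\exp V)^*\tau_H\quad\text{for }H\in\Gamma(X,\Lambda_7).$$
By (1.2), for $V$ small in $C^1$, the immersion $\exp V$ is Cayley exactly when $F(V)=0$.

Let $D$ be the linearization of $F$ at $0$. It is elliptic. When $L$ is Cayley it is a Dirac operator [Mc], and $L$ is called **unobstructed** if $D$ is onto.

For a 4-plane $\xi$, define the normal vector $D^\flat_\xi H$ by $\langle V,D^\flat_\xi H\rangle=d\tau_H(V\wedge\xi)$. It depends linearly on $\nabla H$ alone. By Stokes' Theorem, a compactly supported variation with velocity $V$ satisfies
$$\frac d{ds}\int_{L_s}\tau_H=\int_{L_s}\langle V,D^\flat H\rangle.\tag{1.3}$$

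**LEMMA 1.2.** (a) *On a Cayley submanifold, $D^*(\pi H)=D^\flat H$.*

(b) *At each point, $|\nabla H|\le C\int_{G_x(\Phi)}|D^\flat_\xi H|\,d\xi$.*

**Proof.** When $\tau$ vanishes on $L$, the left side of (1.3) is $\int\langle DV,H\rangle$. This gives (a).

Every 5-plane contains a Cayley plane [HL₂, §6]. So if the right side of (b) vanishes, then $d\tau_H=0$ at $x$. Exterior multiplication $\Lambda^1\otimes\Lambda^4_7\to\Lambda^5$ is an isomorphism [Fz], and therefore $\nabla H=0$ at $x$. Thus both sides of (b) are norms on the same finite-dimensional space. ∎

### Neck Pairs

Fix $H$. Consider two $H$-special planes which, as unoriented planes and in some order, are SU(4)-equivalent to $\mathbf R^4$ and $\operatorname{diag}(e^{i\theta_1},\dots,e^{i\theta_4})\mathbf R^4$, with $\theta_k>0$ and $\sum\theta_k=\pi$. This is an open condition, since the angle sum of a transverse special pair lies in $\pi\mathbf Z$.

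Lawlor [La] constructed a special Lagrangian $\mathcal L\cong S^3\times\mathbf R$ asymptotic to such a pair and depending smoothly on it (see also [J₂]). After a dilation, its ends are graphs $x+J\nabla u^\pm(x)$ over the two planes, where
$$u^\pm=\pm\Gamma+O(|x|^{-3}),\qquad \Gamma=\frac1{4\pi^2|x|^2},\tag{1.4}$$
with corresponding estimates for all derivatives. We write $\xi\to_H\xi'$ if $u^+$ belongs to $\xi$ and $u^-$ to $\xi'$. This is equivalent to $\xi'\to_{-H}\xi$.

**DEFINITION 1.3.** Two Cayley planes form a **neck pair** if $E_\xi\cap E_{\xi'}$ is a line and $\xi\to_H\xi'$ for a unit vector $H=H(\xi,\xi')$ in that line.

By Lemma 1.1 the neck pairs form an open set, on which $H(\xi,\xi')=-H(\xi',\xi)$ is continuous.

Fix an $H$-special plane $\xi$. The elements $g\in\mathrm{SU}(4)$ for which $(\xi,g\xi)$ is a neck pair with vector $H$ form an open set. It is non-empty, because two generic 3-planes in $H^\perp\cong\mathbf R^6$ are transverse. Some power of a non-empty open subset of a compact connected group is the whole group. Hence:

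$(*)$ *Any two $H$-special planes, equal or not, are joined by a chain of neck pairs $\xi_0\to_H\xi_1\to_H\dots\to_H\xi_k$ with $k\ge1$.*

**PROPOSITION 1.4.** *There exist a finite set $S=S_1\sqcup\dots\sqcup S_6$ of Cayley planes in $\mathbf R^8$, disjoint neighborhoods $O_s$ of its elements, a compact set $\mathcal T$ of neck pairs, and a constant $C$ with the following property.*

*For any Cayley planes $\xi_1,\dots,\xi_6$, there is a connected graph on $S\sqcup\{1,\dots,6\}$ in which $i$ is joined only to vertices of $S_i$. For every choice of Cayley planes $\xi_s\in O_s$, each edge gives a pair in $\mathcal T$, and for all $v_a\in E_{\xi_a}$,*
$$\min_{Q\in\Lambda_7}\sum_a|v_a-\pi_{\xi_a}Q|\le C\sum_{\text{edges }ab}\langle v_a-v_b,H(\xi_a,\xi_b)\rangle_+.\tag{1.5}$$

**Proof.** First take a finite set $S$ alone, with all its neck pairs as edges. We claim that if $S$ is dense enough, then the right side of (1.5) vanishes only for families of the form $v_s=\pi_sQ$.

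Subtracting such a family does not change the right side. So if the claim fails, there are ever denser sets carrying counterexamples with
$$\max_s|v_s|=\min_Q\max_s|v_s-\pi_sQ|=1.$$
A subsequence of the sets $\{(s,v_s)\}$ has a Hausdorff limit $\mathcal R$, which projects onto the set of all Cayley planes. If $(\xi,v)$ and $(\xi',v')$ lie in $\mathcal R$ and $(\xi,\xi')$ is a neck pair with vector $H$, then $\langle v,H\rangle\le\langle v',H\rangle$.

By $(*)$ there is a function $f$ on $\Lambda_7$ with $\langle v,H\rangle=f(H)$ whenever $(\xi,v)\in\mathcal R$ and $H\in E_\xi$. This function is linear on every 4-plane, so $f=\langle Q,\cdot\rangle$ for some $Q$. Then $\max_s|v_s-\pi_sQ|\to0$, a contradiction.

By homogeneity and compactness, the claim gives (1.5) for $S$, and also for small perturbations of $S$ with the same edges. Any two of the spaces $E_\xi$ meet non-trivially, so $(*)$ also shows that the graph is connected when $S$ is dense enough.

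For each $\xi$, every unit vector of $E_\xi$ is of the form $H(\xi,\xi')$. By compactness there is a compact set of neck pairs with the following property. If $S_i$ is dense enough and we join $\xi$ to its partners $s\in S_i$ in that set, then
$$|v|\le C\sum_s\langle v,H(\xi,s)\rangle_+\qquad\text{for all }v\in E_\xi.$$
This persists under small perturbations of the planes $s$. Applying it to $v_i-\pi_{\xi_i}Q$ completes the proof. ∎

## 2. Signed Cycles.

Let $G_\epsilon\subset\mathbf G$ be the fibrewise open $\epsilon$-neighborhood of $G(\Phi)$. Its fibres are connected. A submanifold is **$\epsilon$-Cayley** if its tangent planes lie in $G_\epsilon$.

A compact submanifold $A$ defines a measure $\mu_A$ on $\mathbf G$, the image of its volume under the Gauss map. Every measure $\mu$ on $\mathbf G$ has a **current** $\beta\mapsto\int\beta(\xi)\,d\mu$. Diffeomorphisms act on these measures, with the Jacobian factor that makes $\Psi_\#\mu_A=\mu_{\Psi(A)}$.

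**DEFINITION 2.1.** A **signed $\epsilon$-cycle** is a pair $Z=(P,N)$ of compact $\epsilon$-Cayley submanifolds, together with an orientation-preserving identification of collars of $\partial P$ and $\partial N$ under which the immersions agree. We set $\mu_Z=\mu_P-\mu_N$ and denote the homology class of $P-N$ by $[Z]$.

The measures $\mu_Z$ form a group, since we may take disjoint unions and exchange $P$ with $N$.

**LEMMA 2.2.** *The classes of signed $\epsilon$-cycles span $H_4(X;\mathbf Q)$.*

**Proof.** By theorems of Thom and Whitney, it suffices to represent the class of a closed connected immersed $Y^4$. After an isotopy, $Y$ has a Cayley tangent plane at some point. Choose a positive Morse function $u$ whose critical points are all very near that point.

Away from the critical points put $e=\nabla u/|\nabla u|$ and write $TY=e\wedge\zeta$, where $\zeta$ spans $\ker du$. Let $w$ be the unit vector for which $w\wedge\zeta$ is Cayley. Near the critical points $w$ is close to $e$. We alter $w$ to equal $e$ there, keeping $w\wedge\zeta$ in $G_{\epsilon/2}$. Then $a=\langle w,e\rangle$ and the normal field $b=w^\perp/|\nabla u|$ extend smoothly over $Y$, with $a=1$ and $b=0$ near the critical points.

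Let $\chi(t)$ equal $1$ near $-1$ and $0$ near $1$. Take a large integer $R$, and then a small $h>0$ such that $h\mathbf Z$ contains no critical value. For $\sigma\in\{0,1\}$ and $k\in\mathbf Z$ set
$$Y_{\sigma,k}=\{(t,x)\in[-1,1]\times Y:\ u(x)=h(Rt\,a(x)+\sigma\chi(t)+k)\},$$
and map this set to $X$ by $(t,x)\mapsto\exp_x(hRt\,b(x))$.

Near the critical points this is a smooth domain in $Y$. Elsewhere it is an immersed manifold with boundary, whose tangent planes tend uniformly, as $h\to0$, to the planes spanned by $(Rw+\sigma\chi'e)\wedge\zeta$. So it is $\epsilon$-Cayley.

Now $Y_{1,k}$ agrees with $Y_{0,k}$ near $t=1$, and with $Y_{0,k+1}$ near $t=-1$. Hence $P=\bigsqcup_kY_{0,k}$ and $N=\bigsqcup_kY_{1,k}$ form a signed cycle. For fixed $x$, the paths $t\mapsto Rt\,a+\sigma\chi+k$, taken with signs $(-1)^\sigma$, add up to the real line. So $P-N$ projects to $Y$ with degree one. ∎

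**LEMMA 2.3.** *If $f\in C^\infty(\mathbf G)$ satisfies $\int f\,d\mu_Z=0$ for every signed $\epsilon$-cycle $Z$, then $f$ agrees on $G_\epsilon$ with an exact 4-form.*

**Proof.** An $\epsilon$-Cayley disk and a small compactly supported perturbation of it form a signed cycle. So the integral of $f$ is unchanged by such perturbations.

Write the disks as graphs in local coordinates. The second variation vanishes, and so does its principal symbol. This says that at each point the integrand, as a function of the slope matrix, is affine along rank-one lines. In particular it is affine in each matrix entry, so it is locally a polynomial. That polynomial is affine along all rank-one lines, and is therefore a linear combination of minors, including the constant [Da, Thm. 5.20].

Since the fibres of $G_\epsilon$ are connected, $f(\xi)=\beta(\xi)$ on $G_\epsilon$ for a unique smooth 4-form $\beta$. The first variation gives $d\beta(V\wedge\xi)=0$ for all $V$ and all $\xi\in G_\epsilon$. Hence $d\beta=0$. By Lemma 2.2 the periods of $\beta$ vanish. ∎

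We now introduce an averaging operator. Choose finitely many vector fields whose 1-jets span at every point. Let $\Psi_s$ be the time-one flow of their linear combination with coefficients $s$. For a smooth probability density $ds$ supported near $s=0$, put
$$\mathcal S\mu=\int(\Psi_s)_\#\mu\,ds.$$
The maps $s\mapsto\Psi_s(\xi)$ are submersions into $\mathbf G$, so $\mathcal S$ has a smooth kernel. We identify $\mathcal S\mu$ with its density, and we call $\mathcal S$ **fine** if the support of $ds$ is small.

**PROPOSITION 2.4.** *Let $\mu$ be a measure on $G(\Phi)$ whose current $T$ is closed. Fix $\epsilon,\delta>0$ and $\mathcal S$. For every rational class $\gamma$ sufficiently near $[T]$, there are a signed $\epsilon$-cycle $Z$ and an integer $m>0$ with*
$$[Z]=m\gamma,\qquad \sup\big|\tfrac1m\mathcal S\mu_Z-\mathcal S\mu\big|<\delta.$$

**Proof.** Suppose $\mathcal S\mu$ is not in the uniform closure of the real span of the $\mathcal S\mu_Z$. The Hahn–Banach Theorem gives a separating measure. Applying the adjoint of $\mathcal S$ to it, we get a smooth function which annihilates every $\mu_Z$ but not $\mu$. This contradicts Lemma 2.3, since $T$ is closed.

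So $\mathcal S\mu$ is a uniform limit of rational combinations of the $\mathcal S\mu_Z$, and their homology classes tend to $[T]$. To reach $\gamma$, add small rational multiples of fixed signed cycles whose classes form a basis. Then clear denominators. ∎

## 3. Almost Cayley Submanifolds.

Let $A$ be a compact submanifold, and fix $R\ge1$. A **sheet** of $\Psi_s(A)$ at $x$, at scale $r$, is a component of the preimage of $B(x,2Rr)$ which meets $B(x,Rr)$ and misses $\partial A$. We view sheets in normal coordinates dilated by $1/r$. Affine planes are written $b+\xi$ with $b\in\xi^\perp$.

**LEMMA 3.1.** *As $r\to0$, the sheets converge smoothly to flat disks. The $s$-average of their counting measure, divided by $r^4$, converges weakly to $(\mathcal S\mu_A)(x,\xi)\,d\xi\,db$ on the planes meeting $B_R$. Both statements are uniform in $x$.*

**Proof.** The first statement follows from compactness. For the second, any continuous function on the planes meeting $\overline B_R$ is obtained by integrating over each plane a continuous function $f(y,\xi)$ supported in $B_{2R}$. Compute
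$$r^{-8}\int f\big((y-x)/r,\xi\big)\,d\mathcal S\mu_A$$
once from the density and once sheet by sheet. The part of $A$ within distance $O(r)$ of $\partial A$ contributes only $O(r)$ to the density. ∎

To **sample** $A$ is to replace it by $\bigsqcup_{i=1}^k\Psi_{s_i}(A)$, where the $s_i$ are equidistributed for $ds$. A normalizing integer $m$ is then replaced by $km$. For fixed $r$ and large $k$, sample averages approximate $s$-averages uniformly in $x$. So Lemma 3.1 also counts the sheets of a large sample.

**LEMMA 3.2.** *Let $(P,N)$ be a signed $\epsilon$-cycle. Suppose $N$ is covered by its collar $U_0$ and by open sets $U_1,\dots,U_k$ in its interior. Suppose there are orientation-preserving open embeddings $j_i:U_i\to P$ with disjoint images which commute with the immersions, where $j_0$ is the given identification.*

*Then the class of $P-N$ contains a closed $C\epsilon$-Cayley submanifold $L$ with $\mu_L$ arbitrarily close to $\mu_P-\mu_N$. Here $C$ is absolute.*

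**Proof.** Choose compact sets $K_i\subset U_i$ covering $N$. Suppose inductively that a neighborhood $U$ of $K=K_0\cup\dots\cup K_{i-1}$ has been embedded in $P$ by a map $j$, with image disjoint from the images of $j_i,\dots,j_k$.

Choose a function $\rho$ on $N$, with $0$ as a regular value, which is negative on $K\setminus U_i$ and positive on $K_i\setminus U$. Choose a compact smooth domain $\Sigma\subset\{\rho=0\}\cap U\cap U_i$ whose interior contains $\{\rho=0\}\cap(K\cup K_i)$.

Cut $P$ along $j(\Sigma)$ and $j_i(\Sigma)$, and reglue crosswise. Then $j$ on $\{\rho\le0\}$ and $j_i$ on $\{\rho\ge0\}$ together embed a neighborhood of $K\cup K_i$. The new $P$ is immersed except along the surface $\partial\Sigma$. There it is a branched double cover $(y,\zeta)\mapsto(y,z=\zeta^2)$ of $N$, where $z$ is a complex normal coordinate to $\partial\Sigma$ in $N$, orthonormal along $\partial\Sigma$.

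We remove the branching as follows. For orthonormal $e_1,e_2$, the form $\Phi(e_1,e_2,\cdot,\cdot)$ defines a complex structure on their orthogonal complement. The product of $e_1\wedge e_2$ with any complex line is Cayley. Apply this with $e_1\wedge e_2=T\partial\Sigma$.

The normal bundle of $N$ has rank four, so it has a unit section $n_1$ over $\partial\Sigma$. Let $n_2$ be the normal projection of the image of $n_1$ under this complex structure. Extend both fields, and replace the branched cover by
$$(y,\zeta)\longmapsto\exp_{(y,\zeta^2)}\big(t\chi(|z|)(\operatorname{Re}\zeta\;n_1+\operatorname{Im}\zeta\;n_2)\big),$$
where $\chi$ is a cut-off function equal to $1$ near $0$.

For small $t>0$ this is an immersion. Near $z=0$ its tangent planes are within $C\epsilon$ of products of $T\partial\Sigma$ with complex lines. Away from $z=0$ they tend to those of $N$ as $t\to0$. The homology class is unchanged, and the change in the measure tends to zero.

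We make this change in a thin tube that avoids all the embedded sets. Later steps do not touch the tube, so the constant $C$ does not accumulate.

At the end, $N$ is embedded in $P$ as an open and closed subset containing $\partial P$. Let $L$ be its complement. ∎

**THEOREM 3.3.** *Let $\mu$ be a smooth positive measure on $G(\Phi)$ whose current $T$ is closed. Fix $\epsilon>0$ and a weak neighborhood $\mathcal U$ of $\mu$. For every rational $\gamma$ sufficiently near $[T]$, there are a closed $\epsilon$-Cayley submanifold $L$ and an integer $m>0$ with $[L]=m\gamma$ and $\frac1m\mu_L\in\mathcal U$.*

**Proof.** It suffices to make $L$ $C\epsilon$-Cayley with $C$ absolute. Choose $\mathcal S$ so fine that the $\Psi_s$ move planes by less than $\epsilon$ and $\mathcal S^2\mu$ is interior to $\mathcal U$. We also require that the fibre measures of $\mathcal S^2\mu$ give a uniformly positive mass to every $\epsilon$-ball centered at a Cayley plane.

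Take $(P,N)$ and $m$ from Proposition 2.4, with $\delta$ small in terms of these choices. Let $p$ and $n$ be the densities of $\frac1m\mathcal S\mu_P$ and $\frac1m\mathcal S\mu_N$. Then $n\le p+\delta$.

*Step 1. We make $N$ small.* Fix a small $\sigma>0$. Partition the affine planes meeting the unit ball into finitely many classes with negligible boundaries. Take the classes so small that, for two planes in one class which meet $B_{1-2\sigma}$, interpolating between them across $B_1\setminus B_{1-\sigma}$ moves tangent planes by less than $\sigma$.

By Vitali's theorem, choose finitely many disjoint small balls covering all but $\sigma$ of the volume of $X$. Then take a large sample of $(P,N)$. In each ball and each class, pair off as many sheets of $N$ as possible with sheets of $P$.

For each pair meeting $B_{1-2\sigma}$, deform the sheet of $P$ inside the ball so that it agrees with its partner over $B_{1-\sigma}$. Then delete from both sheets the same smooth open disk, containing their part in $B_{1-2\sigma}$.

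The result is a signed cycle, again denoted $(P,N)$, with the same normalized class. By Lemma 3.1, the normalized volume of what remains of $N$ is at most $\int(n-p)_+$ plus an arbitrarily small error. So for small $\sigma$ we have $\frac1m\operatorname{vol}N=O(\delta)$, and $\frac1m\mu_P$ is within $O(\delta)$ of $\mathcal S\mu$ in the bounded Lipschitz metric.

*Step 2. We cover $N$ by $P$.* Let $P^\circ$ be $P$ minus its collar, and let $N^\circ$ be $N$ minus a smaller collar. The collar has volume at most $\operatorname{vol}N$. Hence the densities $\frac1m\mathcal S\mu_N$ and $\frac1m\mathcal S\mu_{P^\circ}-\mathcal S^2\mu$ are uniformly $O(\delta)$.

For small $r$, cover $X$ by balls $B(x,r)$. Color them with an absolutely bounded number of colors, so that the balls $B(x,10r)$ of each color are disjoint. Take a sample made up of equally large equidistributed subsamples, one for each color.

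Apply Lemma 3.1 with $R=2$. At most $O(\delta)mr^4$ sheets of $N$ meet $N^\circ\cap B(x,r)$. Within distance $C\epsilon$ of each of them there are at least $cmr^4$ sheets of $P^\circ$ from the subsample of that ball's color. Here $c>0$ does not depend on $\delta$.

So for small $\delta$ we can give these sheets of $N$ distinct partners. Deform each partner inside $B(x,3r)$ so that it contains the part of its $N$-sheet in $B(x,2r)$. The result is $C\epsilon$-Cayley. The deformed disks are disjoint in $P$, and their normalized volume is $O(\delta)$. Lemma 3.2 now applies. ∎

### Magnification

We shall work in the metric $\lambda^2g$ with $\lambda$ large, rescaling $\Phi$ and $\tau$ accordingly. In this metric choose a maximal 1-separated set $\{x_i\}$. For $H\in\Gamma(\Lambda_7)$ put
$$[H]=\sum_i\sup_{B(x_i,1)}\big(|\nabla H|+|\nabla^2H|\big),\qquad [[H]]=[H]+\sum_i\sup_{B(x_i,1)}|H|.$$
Using balls of a larger fixed radius changes these quantities by a bounded factor.

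**PROPOSITION 3.4.** *Let $\mu$ be as in Theorem 3.3, with fibre measures $\mu_x$, and suppose $\gamma=[T]$ is rational. There are closed submanifolds $L_j$ with $[L_j]=m_j\gamma$ and $\frac1{m_j}\mu_{L_j}\to\mu$, and numbers $\lambda_j\to\infty$ with $M_j=m_j\lambda_j^{-4}\to\infty$, such that the following hold in the metrics $\lambda_j^2g$.*

(a) *In balls of any fixed radius, the sheets of $L_j$ converge smoothly to flat Cayley disks. Their counting measure, divided by $M_j$, approaches $d\mu_x(\xi)\,db$ weakly. Both statements are uniform in the center $x$.*

(b) *$\big|\int_{L_j}\tau_H\big|\le o(1)\,M_j[H]$ for all $H$.*

**Proof.** Regard smooth currents as 4-forms. Write $\mu=\mu'+\mu''$ with both terms positive, where $\mu''$ is a small multiple of the invariant measure. Its current is $c\Phi$ with $c>0$.

Take finer and finer operators $\mathcal S_j$. Apply Theorem 3.3 to $\mu'$ and $\mu''$, with $\epsilon\to0$ and with rational classes adding up to $\gamma$. This gives $L_j'$ and $L_j''$. We may assume that their normalized averaged measures differ from $\mathcal S_j\mu'$ and $\mathcal S_j\mu''$ by terms tending to zero in $C^\infty$. The corresponding closed forms satisfy $T_j'\to T-c\Phi$ and $T_j''\to c\Phi$ in $C^\infty$.

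We claim there are diffeomorphisms $\Theta_j$, tending to the identity in $C^1$, such that
$$\pi_7(T_j'+\Theta_j^*T_j'')=0.\tag{3.1}$$
Up to a constant, $\mathcal BV=\pi_7(\mathcal L_V\Phi)$ is the $\Lambda_7$-component of the Dirac operator $TX\to\mathbf R\oplus\Lambda_7$. So $\mathcal B\mathcal B^*$ is a positive multiple of $\nabla^*\nabla$, by the Lichnerowicz formula.

With $\Theta=\exp(\mathcal B^*K)$, equation (3.1) is an elliptic equation for $K\in\Gamma(\Lambda_7)$. Its limiting linearization is invertible on the orthogonal complement of the parallel sections. The left side of (3.1) always lies in that complement, because for parallel $H$ the form $\tau_H$ is closed and vanishes on $\gamma$. The implicit function theorem and elliptic regularity prove the claim.

Let $L_j$ be a sample of the family $\Psi_s(L_j')\sqcup\Theta_j^{-1}\Psi_s(L_j'')$. The fibre measures of the normalized average of this family tend weakly to $\mu_x$, uniformly in $x$. Lemma 3.1 applies to the family with the same proof. So (a) holds if we first take $\lambda_j$ large and then take the sample large.

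Fix $\lambda_j$ and let the sample grow. By (3.1), the functionals $M_j^{-1}\int_{L_j}\tau_H$ are bounded measures tending weakly to zero. They vanish on parallel sections. The sections with $[H]\le1$ that are orthogonal to the parallel sections form a precompact subset of $C^0$. This gives (b). ∎

## 4. Choosing the Necks.

We now fix the sequence of Proposition 3.4 and drop the index $j$. Lengths refer to $\lambda^2g$. In §§4–5, $o(1)$ refers to $j\to\infty$ with all other parameters fixed. Constants may depend on $X$ and $\mu$, but never on $j$.

Let $\ell>0$ be small, and let $\{z_q\}$ be a maximal $\ell$-separated subset of $X$. The **cell** $\mathcal A_q$ is the set of sheets of $L$ in $B(z_q,1)$ which meet $B(z_q,2\ell)$. Each $A\in\mathcal A_q$ is within $o(1)$ of an affine Cayley plane, whose direction we call $\xi_A$. Write $E_A$ and $\pi_A$ for $E_{\xi_A}$ and $\pi_{\xi_A}$.

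If $(\xi_A,\xi_B)\in\mathcal T$, then $A$ and $B$ cross at exactly one point, within distance $C\ell$ of $z_q$. For such a crossing $e$ we write $A_e^+=A$, $A_e^-=B$ and $H_e=H(\xi_A,\xi_B)$. Its two preimages in $L$ are $p_e^\pm$.

**PROPOSITION 4.1.** *There are constants $\kappa,C>0$, independent of $\ell$, such that for large $j$ one can choose a set $\mathcal E_q$ of such crossings in each cell with the following properties.*

(i) *The points $p_e^\pm$, taken over all cells, are $\kappa\ell$-separated in $L$.*

(ii) *The graph $(\mathcal A_q,\mathcal E_q)$ is connected.*

(iii) *For any vectors $v_A\in E_A$ there is $U\in\Lambda_7$ with*
$$\sum_{A\in\mathcal A_q}|v_A-\pi_AU|\le C\sum_{e\in\mathcal E_q}\langle v_{A_e^+}-v_{A_e^-},H_e\rangle_+.$$

**Proof.** Put $\nu=\ell^4M$. By Proposition 3.4(a), a cell has at most $C\nu$ sheets, and at least $c\nu$ of them have direction in any one of finitely many given open sets. For fixed $\kappa$ and large $j$, at most $C\kappa^4\nu$ sheets pass within $\kappa\ell$ of any given point.

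Fix two Cayley planes whose spaces $E$ span $\Lambda_7$. Choose maps $A\mapsto A^1$ and $A\mapsto A^2$ from $\mathcal A_q$ to the sheets with directions near these two planes, each map at most $C$-to-one. Given the vectors $v_A$, let $Q_A$ be the least-squares solution of $\pi_{A^1}Q=v_{A^1}$, $\pi_{A^2}Q=v_{A^2}$.

Put an auxiliary expander graph on $\mathcal A_q$, that is, a graph of bounded degree with Cheeger constant bounded below [HLW]. Taking $U$ to be the coordinatewise median gives
$$\sum_A|Q_A-U|\le C\sum_{A\sim B}|Q_A-Q_B|.\tag{4.1}$$

To each edge $A\sim B$ associate the six **terminals** $A,A^1,A^2,B,B^1,B^2$. Each sheet is a terminal of boundedly many edges. A **candidate** for this edge is a choice, for each $s\in S$, of a sheet of $\mathcal A_q$ with direction in $O_s$, different from the six terminals. The graph of Proposition 1.4 assigns a set of crossings to each candidate. By (1.5), the positive parts at these crossings bound
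$$|Q_A-Q_B|+|v_A-\pi_AQ_A|+|v_B-\pi_BQ_B|$$
up to a constant. With (4.1), this shows that any choice of one candidate for each edge gives (ii) and (iii).

It remains to arrange (i). Let $k=|S|$. Each edge has at least $c\nu^k$ candidates. Suppose two crossings of one candidate lie on a common sheet. Since a non-terminal is joined to at most one terminal, one of the other two sheets is freely chosen. So at most $C\kappa^4\nu^k$ candidates violate (i) internally, and we discard them.

Say that two candidates, possibly from different cells, **conflict** if together they violate (i). Fix $p\in L$, and consider the candidates having a crossing within $\kappa\ell$ of $p$ in $L$. Only boundedly many cells are involved. One sheet of the crossing is determined by $p$, and the other is one of at most $C\kappa^4\nu$ sheets.

A candidate is specified by $k+1$ choices, each from at most $C\nu$ options: the edge, and the $k$ sheets. No two terminals are joined, so the two sheets of the crossing constrain two different choices. The count is therefore at most $C\kappa^4\nu\cdot\nu^{k-1}$. Hence each candidate conflicts with at most $C\kappa^4\nu^k$ others.

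Haxell's theorem [Hx] states that if the vertices of a graph of maximal degree $\Delta$ are partitioned into sets of size at least $2\Delta$, then some independent set meets each of them. For small $\kappa$ it applies to the conflict graph. ∎

From now on the chosen crossings are called **necks**.

## 5. The Linear Problem.

At each neck choose a chart in which the two sheets are exactly a linear neck pair. We can do this so that, as $j\to\infty$, the forms $\Phi$ and $\tau$ converge smoothly to the standard ones, uniformly over the necks. We call the standard structure in this chart the **flat model**. Its vector $H$ is within $o(1)$ of $H_e$, and we denote it by $H_e$ also.

Put $r_0=\kappa\ell/10$. Let $\chi(|x|/r_0)$ be a fixed cut-off function, equal to $1$ for $|x|\le r_0$ and to $0$ for $|x|\ge2r_0$. On the punctured disks about $p_e^\pm$ define
$$W_e=\pm J\nabla(\chi\Gamma),\qquad b_e=\pm\Delta(\chi\Gamma)\,H_e,$$
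projected to the normal bundle and to $E$ respectively.

The field $W_e=O(|x|^{-3})$ is the first-order effect of opening the neck, and $b_e$ is the error made by cutting it off. The section $b_e$ is smooth. In the flat model its integral over the disk about $p_e^\pm$ is $\pm H_e$, and
$$DW_e=b_e-(\delta_{p_e^+}-\delta_{p_e^-})H_e.$$
The two point masses cancel when paired with an ambient section. Together with Lemma 1.2(a), this gives the local estimates
$$|D^*\pi H-D^\flat H|\le o(1)|H|_{C^1},\qquad\Big|\int\langle b_e,H\rangle-\int\langle W_e,D^\flat H\rangle\Big|\le o(1)\|H\|_{C^1}.\tag{5.1}$$

We record each error both pointwise and through its pairing with ambient sections. An **error** is a pair $z=(F,I)$, where $F$ is a section of $E$ over $L$ and $I$ is a linear functional on $\Gamma(X,\Lambda_7)$. Its **norm** and its **defect** are
$$\|z\|=\max\Big\{\|F\|_{C^{1/2}},\ \sup_H\frac{|I(H)|}{M[H]}\Big\},\qquad\operatorname{def}z=\sup_H\frac{|I(H)-\int_L\langle F,H\rangle|}{M[[H]]}.$$
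Finiteness of the norm includes the requirement that $I$ vanish on parallel sections.

The unknown is $y=(V,c)$, where $V$ is a normal field and $c=(c_e)$ has one real entry for each neck. We set $\|y\|=\|V\|_{C^{1,1/2}}+\max|c_e|$ and
$$\mathbf Ay=\Big(DV+\sum c_eb_e,\quad H\mapsto\int_L\big\langle V+\sum c_eW_e,\,D^\flat H\big\rangle\Big).$$

Write $\|h\|_1=M^{-1}\int_L|h|$. For $h\in\Gamma(L,E)$ and $H\in\Gamma(X,\Lambda_7)$, the quantity dual to $\mathbf A$ under the constraint $c_e\ge0$ is
$$\mathcal D(h,H)=\|D^*h+D^\flat H\|_1+\frac1M\sum_e\Big(\int_L\langle h,b_e\rangle+\langle W_e,D^\flat H\rangle\Big)_+.$$

We begin with an inequality in $\mathbf R^8$. Let $U:B_8\to\Lambda_7$ be continuous, and let $\Pi=b+\xi$ be an affine Cayley plane. Denote by $\delta_\Pi(U)$ the distance in $L^1(\Pi\cap B_8)$ from $\pi_\xi U$ to the kernel of $D^*$.

**LEMMA 5.1.** $\displaystyle\min_{Q\in\Lambda_7}\int_{B_5}|U-Q|\le C\iint\delta_{b+\xi}(U)\,db\,d\xi.$

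**Proof.** Call the double integral $\delta$. Choose a smooth radial probability density $\rho$ on $\mathbf R^4$ supported in $\frac12<|y|<1$. Elements of $\ker D^*$ are harmonic, so the mean value property gives
$$\int d\xi\int_{B_7}\Big|\pi_\xi U(x)-\int_\xi\pi_\xi U(x+y)\rho(y)\,dy\Big|\,dx\le2\delta.$$
The average of $\pi_\xi$ is $\frac47$ times the identity. Hence $\|U-k*U\|_{L^1(B_7)}\le C\delta$ for a matrix kernel $k$ supported in the unit ball. This kernel is smooth, because Spin(7) is transitive on $S^7$.

Now let $k_0$ be any smooth scalar kernel supported in the unit ball. Slice by planes parallel to $\xi$ and integrate by parts on each. On $B_7$ this gives
$$|D_\xi^\flat(k_0*U)|\le C\int\delta_{b+\xi}(U)\,db.$$
By Lemma 1.2(b), $|\nabla(k_0*U)|\le C\delta$. Applying this to the entries of $k$, we find that $k*U$ is within $C\delta$ of a constant. ∎

**LEMMA 5.2.** *If $\ell$ is small enough, there is a constant $C$ such that the following holds for large $j$. Let $H$ be orthogonal to the parallel sections, and put $\mathcal N=\|h\|_1+[H]$ and $\mathcal D=\mathcal D(h,H)$. Then there is $H'\in\Gamma(\Lambda_7)$ with*
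$$\|h+\pi(H-H')\|_1+[H']\le C\mathcal D+\tfrac12\mathcal N,\qquad[[H-H']]\le C(\mathcal D+\mathcal N).$$

**Proof.** In this proof, constants that depend on $\ell$ are written $C_\ell$.

Fix $i$, and let $B_\rho=B(x_i,\rho)$. Trivialize $\Lambda_7$ over $B_{40}$ by radial parallel transport. A constant section $Q$ then satisfies $|\nabla Q|+|\nabla^2Q|\le C\lambda^{-2}|Q|$. Let $Q_i$ be the constant section with value $H(x_i)$, and put $v=h+\pi(H-Q_i)$. Define
$$n_i=\frac1M\int_{L\cap B_{40}}|v|,\qquad t_i=\frac1M\int_{L\cap B_{40}}|D^*v|+\frac1M\sum_{e\in B_{20}}\Big(\int\langle v,b_e\rangle\Big)_+.$$
The Poincaré inequality on $X$, rescaled, gives $\sum_i|Q_i|\le C\lambda[H]$. So the terms $\lambda^{-2}|Q_i|$ add up to $o(1)[H]$, and (5.1) yields
$$\sum n_i\le C\mathcal N,\qquad\sum t_i\le C\mathcal D+o(1)\mathcal N.\tag{5.2}$$
Let $\varepsilon_i$ denote any quantity bounded by $C_\ell t_i+(C\ell+o(1))n_i$.

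*Step 1. We replace $v$ by a solution of $D^*\bar v=0$.* Let $A$ be a sheet in $B_{40}$ which meets $B_{20}$. For compactly supported $V$ on $A$ we have $\sup|V|\le C\|DV\|_{L^5}$, since $D$ is a small perturbation of the flat Dirac operator. By duality there is $v'$ with $D^*v'=D^*v$ and $\int_A|v'|\le C\int_A|D^*v|$. Put $\bar v=v-v'$. Interior estimates give
$$\frac1M\sum_A\|\bar v\|_{C^2(A\cap B_{15})}\le C(n_i+t_i).\tag{5.3}$$

*Step 2. We approximate $\bar v$ by an ambient section.* For each cell centered in $B_{11}$, apply Proposition 4.1(iii) to the values of $\bar v$ on its sheets near $z_q$, projected to the spaces $E_A$. This gives a vector $U_q$.

Each term $\langle v_{A_e^+}-v_{A_e^-},H_e\rangle$ differs from $\int\langle\bar v,b_e\rangle$ by at most $C\ell+o(1)$ times the $C^1$-norms of $\bar v$ on the two sheets. Replacing $\bar v$ by $v$ in this integral costs at most $C_\ell\int|v'|$.

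A sheet carries at most $C$ necks of any one cell, and each sheet in (5.3) meets at most $C\ell^{-4}$ cells. Multiply the inequalities by $\ell^4/M$ and add them. Let $U=\sum\rho_qU_q$, where $\{\rho_q\}$ is a partition of unity subordinate to the balls $B(z_q,2\ell)$ with $|\nabla\rho_q|\le C/\ell$. We obtain
$$\frac1M\int_{L\cap B_{10}}|\bar v-\pi U|\le\varepsilon_i,\qquad\|U\|_{C^1(B_{10})}\le C_\ell(n_i+t_i).\tag{5.4}$$

*Step 3. We replace $U$ by a constant.* Each sheet $A$ is within $o(1)$ of a Cayley plane $\Pi$. On $\Pi\cap B_8$, the section $\bar v$ is within $o(1)\|\bar v\|_{C^2}$ of a solution of the flat equation. Also, $\delta_\Pi(U)$ is continuous in $\Pi$, uniformly for $U$ bounded in $C^1$.

So (5.3), (5.4) and Proposition 3.4(a) give $\iint\delta_\Pi(U)\,db\,d\mu_x\le\varepsilon_i$. Since $\mu$ has positive density, Lemma 5.1 gives a constant $Q$ with $\int_{B_5}|U-Q|\le\varepsilon_i$. Using Proposition 3.4(a) once more and putting $Q_i'=Q_i+Q$, we get
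$$\frac1M\int_{L\cap B(x_i,4)}|h+\pi(H-Q_i')|\le\varepsilon_i.\tag{5.5}$$

*Step 4. We patch the constants.* By Proposition 3.4(a), every section $K$ satisfies
$$\sup_{B(x_i,1)}|K|\le\frac CM\int_{L\cap B(x_i,1)}|\pi K|+C\sup_{B(x_i,1)}|\nabla K|.\tag{5.6}$$
Hence $|Q_i'-Q_i|\le C(n_i+\varepsilon_i)$. When $\operatorname{dist}(x_i,x_k)\le3$, (5.5) and (5.6) bound the $C^2$-norm of $Q_i'-Q_k'$ on $B(x_i,1)$ by
$$\varepsilon_i+\varepsilon_k+C\lambda^{-2}(|Q_i'|+|Q_k'|).$$

Set $H'=\sum\chi_iQ_i'$, where $\{\chi_i\}$ is a partition of unity with bounded derivatives, subordinate to the balls $B(x_i,2)$. Summing over $i$ and using (5.2),
$$\|h+\pi(H-H')\|_1+[H']\le C_\ell\mathcal D+(C\ell+o(1))\mathcal N.$$
Choose $\ell$ so that $C\ell\le\frac14$. The second inequality of the lemma follows from the first and (5.6). ∎

We fix this value of $\ell$. From now on constants may depend on it.

**PROPOSITION 5.3.** *There is a constant $C_1$ with the following property. For every $\delta>0$ there is $\delta'>0$ such that, for large $j$, every error $z$ with $\|z\|\le1$ and $\operatorname{def}z\le\delta'$ admits $y=(V,c)$ with*
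$$c_e\ge0,\qquad\|y\|\le C_1,\qquad\|z+\mathbf Ay\|\le\delta.$$

**Proof.** Write $|z|$ and $|y|$ for the norms in which the Hölder norms are replaced by $L^\infty$-norms.

Given $(h,H)$, we may remove the parallel component of $H$ without changing $I(H)$, $[H]$ or $\mathcal D$. With $H'$ from Lemma 5.2,
$$\int\langle h,F\rangle+I(H)=\int\langle h+\pi(H-H'),F\rangle+I(H')+\Big(I(H-H')-\int\langle F,H-H'\rangle\Big).$$
The absolute value of this is at most $M(\alpha\mathcal D+\beta\mathcal N)$, where
$$\alpha=C(|z|+\operatorname{def}z),\qquad\beta=\tfrac12|z|+C\operatorname{def}z.$$

Now $M(\alpha\mathcal D+\beta\mathcal N)$ is the support function of the convex set
$$\{\mathbf A(V,c)+z':\ \sup|V|\le\alpha,\ 0\le c_e\le\alpha,\ |z'|\le\beta\}.$$
This set is compact in the weak topology defined by smooth pairs $(h,H)$. By the Hahn–Banach Theorem it contains $-z$. So there is $y$ with $c\ge0$, $|y|\le2\alpha$ and $|z+\mathbf Ay|\le\beta$.

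By (5.1), $\operatorname{def}(\mathbf Ay)\le o(1)|y|$. We may therefore repeat this step any fixed number $k$ of times. If $\delta'\le2^{-k}/k$ and $j$ is large, the sum $y$ of the corrections satisfies $|y|\le C$ and $|z+\mathbf Ay|\le C2^{-k}$, with $C$ independent of $k$.

Finally we recover the Hölder norms. Split the first component of $z+\mathbf Ay$ by a partition of unity on $L$ at unit scale. Solve away each piece in $W^{1,5}$ on a larger disk, and cut off the solution outside the support of that piece. This changes $V$ by at most $C2^{-k}$ in $L^\infty$.

The new first component involves the local solutions only where they satisfy the homogeneous equation. It is therefore at most $C2^{-k}$ in $C^1$. Then $DV$ is bounded in $C^{1/2}$, and the Schauder estimates bound $V$ in $C^{1,1/2}$. ∎

## 6. The Approximation Theorem.

Fix $\delta_0>0$, to be chosen later. The error $\mathbf A(0,\mathbf 1)$, in which every $c_e$ equals $1$, has bounded norm and defect $o(1)$. Applying Proposition 5.3 to a fixed multiple of it, we obtain $(V^0,c^0)$ with
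$$c_e^0\ge1,\qquad\|(V^0,c^0)\|\le C,\qquad\|\mathbf A(V^0,c^0)\|\le\delta_0.\tag{6.1}$$
This constant $C$, and all constants below, are independent of $\delta_0$.

Let $\eta>0$ be small. In this section $o(1)$ denotes a quantity that tends to zero when first $j\to\infty$ and then $\eta\to0$. In particular, estimates up to $o(1)$ may be checked in the flat models.

At the neck $e$, replace the two disks by the dilated Lawlor neck $t\mathcal L$, with the potentials of its ends multiplied by $\chi$. In the flat model the result is Lagrangian, and it is special Lagrangian over $|x|\le r_0$. Let $\tilde L$ be the manifold obtained with
$$t=t_e=\eta\,(c_e^0)^{1/4}.$$
It is closed and homologous to $L$. It is connected, by Proposition 4.1(ii) and because overlapping cells share sheets. Tildes mark objects belonging to $\tilde L$.

Let $r$ be the distance to the origin on each neck, extended by a constant elsewhere. Then $r\ge c\eta$, and $\tilde L$ has uniformly bounded geometry at scale $r$. Let $|\cdot|_{1/2}$ and $|\cdot|_{3/2}$ denote the scale-invariant $C^{1/2}$ and $C^{1,1/2}$ norms at that scale. Put $w=\eta^4+\eta^5r^{-5}$ and
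$$\|V\|=\sup\frac{|V|_{3/2}}{\eta^4r^{-3}},\qquad\|(F,I)\|=\max\Big\{\sup\frac{|F|_{1/2}}w,\ \sup_H\frac{|I(H)|}{\eta^4M[H]}\Big\}.$$
The defect is defined as before, with $\eta^4M$ in place of $M$. A unit ball of $X$ contains at most $CM$ necks, and the integral of $w$ over its preimage is at most $C\eta^4M$.

We wish to find a zero of $z(V)=(F(V),I_V)$. By (1.3), its linearization at $0$ is
$$\tilde{\mathbf A}V=\Big(\tilde DV,\ H\mapsto\int_{\tilde L}\langle V,D^\flat H\rangle\Big).$$

To move data from $L$ to $\tilde L$, fix a large constant $R$. Let $\zeta$ be a cut-off function which vanishes for $r\le R\eta$ and equals $1$ for $r\ge2R\eta$. Where $\zeta\ne0$, the manifold $\tilde L$ is a graph over $L$, and we identify bundles by orthogonal projection. Let $\tilde W_e$ be the normal velocity of the glued neck with respect to the parameter $t^4$, at $t=t_e$. Define
$$\mathfrak t(V,c)=\eta^4\Big(\zeta V+\sum c_e\tilde W_e\Big),\qquad\mathfrak t(F,I)=\eta^4(\zeta F,I).$$
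Both maps are uniformly bounded. Put $V_0=\mathfrak t(V^0,0)$.

**LEMMA 6.1.** $\|\tilde{\mathbf A}\mathfrak ty-\mathfrak t\mathbf Ay\|\le o(1)\|y\|$ *and* $\|z(0)-\mathfrak t\mathbf A(0,c^0)\|=o(1)$.

**Proof.** The graph has slope $O(\eta^4r^{-4})$. So for $\|y\|\le1$, the difference $\eta^4(\tilde D(\zeta V)-\zeta DV)$ is $O(\eta^3)$ where $\nabla\zeta\ne0$, and $O(\eta^8r^{-5})$ elsewhere. Both are $O(\eta^3w)$.

By (1.4), $\tilde W_e=W_e+O(\eta r^{-4})$ on the graph, and $\tilde W_e=O(\eta^{-3})$ on the rest of the neck. The section $\tilde D\tilde W_e$ vanishes where the neck is Cayley, and equals $b_e+O(\eta)$ elsewhere.

The same estimates show that, after division by $\eta^4$, the two functionals differ by $O(\eta|\log\eta|)\sup(|\nabla H|+|\nabla^2H|)$ at each neck. This proves the first assertion.

By Lemma 1.1 and (1.4), $F(0)=\sum t_e^4b_e+O(\eta^5)$ in the flat models. To compute $I_0-\int_L\tau_H$, integrate (1.3) with respect to $t^4$ from $0$ to $t_e^4$ at each neck. The preceding estimates give
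$$I_0(H)-\int_L\tau_H=\sum t_e^4\int\langle W_e,D^\flat H\rangle+o(1)\,\eta^4M[H].$$
Proposition 3.4(b) completes the proof. ∎

**LEMMA 6.2.** *We have $\operatorname{def}(\tilde{\mathbf A}V)\le o(1)\|V\|$ and $\|z(V_0)\|\le C\delta_0+o(1)$. If $\rho$ is small and $\|V-V_0\|\le\rho$, then*
$$\|dz_V-\tilde{\mathbf A}\|\le C\rho+o(1),\qquad\operatorname{def}z(V)\le(C\rho+o(1))\|z(V)\|.$$

**Proof.** The first statement follows from Lemma 1.2(a). Indeed, in the flat models $\tilde L$ is Cayley except on the annuli $r\approx r_0$, where it is within $O(\eta^4)$ of a Cayley plane.

If $\|V-V_0\|\le\rho$, then
$$r^{-1}|V|_{3/2}\le\rho\eta^4r^{-4}+C\eta^4r^{-1}\le C\rho+o(1).\tag{6.2}$$
At scale $r$, the quantity $F(V)$ is a uniformly smooth function of $(V/r,\nabla V)$. So for $\|V'\|\le1$,
$$|(dF_V-\tilde D)V'|_{1/2}\le C(\rho\eta^4r^{-4}+\eta^4r^{-1})\,\eta^4r^{-4}\le C(\rho+\eta^3)w.$$
By (1.3), the corresponding difference of functionals is bounded by the integral of $Cr^{-1}|V|_{3/2}|V'|$ against the local supremum of $|\nabla H|+|\nabla^2H|$. This is $O(\eta^5)M[H]$. We have proved the estimate for $dz_V$.

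Along the segment from $0$ to $V_0$ the same estimate holds with $\rho=0$. So Lemma 6.1 gives $z(V_0)=\mathfrak t\mathbf A(V^0,c^0)+o(1)$, and (6.1) applies.

Finally, (1.2) and (6.2) give $|\hat\tau(V)-F(V)|\le(C\rho+o(1))|F(V)|$. Since $|V|\le C\eta$, the estimate for the defect follows. ∎

**PROPOSITION 6.3.** *There are constants $C_2,\delta_1>0$ such that the following holds for small $\eta$ and large $j$. If $z$ is an error on $\tilde L$ with $\operatorname{def}z\le\delta_1\|z\|$, then there is $V$ with*
$$\|V\|\le C_2\|z\|,\qquad\|z+\tilde{\mathbf A}V\|\le\tfrac14\|z\|.$$

**Proof.** Assume $\|z\|=1$. At each neck, cut off $F$ between $r_0/2$ and $r_0$. Split the result into a part bounded by $C\eta^5r^{-5}$ and a part bounded by $C\eta^4\le C\eta^4r^{-3}$. Lemma A.1, rescaled to $t_e\mathcal L$, solves away both parts by a field bounded by $C\eta^4r^{-3}$.

Cut these fields off between $r_0/2$ and $r_0$, and call their sum $V'$. Then $\|V'\|\le C$. Up to $o(1)$, the first component of $z+\tilde{\mathbf A}V'$ is supported in $r\ge r_0/2$. Hence
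$$z+\tilde{\mathbf A}V'=\mathfrak tz'+o(1)$$
for an error $z'$ on $L$ with $\|z'\|\le C$ and $\operatorname{def}z'\le\delta_1+o(1)$.

If $\delta_1$ is small, Proposition 5.3 gives $y$ with $\|y\|\le C$ and $\|\mathfrak t(z'+\mathbf Ay)\|\le\frac18$. By Lemma 6.1, $V=V'+\mathfrak ty$ has the required properties. ∎

**THEOREM 6.4.** *Let $\mu$ be a smooth positive measure on $G(\Phi)$ whose current $T$ is closed and has rational homology class. Then there are closed connected immersed Cayley submanifolds $L_k$ and positive integers $m_k$ such that $[L_k]=m_k[T]$ and $\frac1{m_k}\mu_{L_k}\to\mu$. In particular $\frac1{m_k}L_k\to T$. If $\Lambda_7$ has no non-zero parallel section, the $L_k$ can be taken unobstructed.*

**Proof.** With $C$ as in Lemma 6.2, choose $\rho$ so that $C\rho<\min\{\delta_1,1/(4C_2)\}$. Then choose $\delta_0$ so that $2C_2C\delta_0<\rho$. Then take $\eta$ small, and finally $j$ large.

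Starting from $V_0$, define $V_{n+1}-V_n$ by applying Proposition 6.3 to $z(V_n)$. By Lemma 6.2 and induction, the hypothesis on the defect holds at each step, and
$$\|z(V_{n+1})\|\le\tfrac12\|z(V_n)\|,\qquad\|V_{n+1}-V_0\|\le2C_2\|z(V_0)\|<\rho.$$
So $V_n$ converges in $C^{1,1/2}$ to a solution $V_\infty$ of $F(V)=0$. It is smooth by elliptic regularity, and $\exp V_\infty$ is a Cayley immersion in the class $m_j[T]$.

The part of each neck with $r\le\sqrt\eta$ has volume $O(\eta^2)$. By (6.2), the remaining points and tangent planes are within $o(1)$ of those of $L_j$. Letting $\eta\to0$, with $j\to\infty$ fast enough, gives the convergence of the measures.

Now suppose there are no non-zero parallel sections. Each section $\hat F$ of the bundle $E$ of the Cayley immersion $\exp V_\infty$ defines, after parallel transport to $\tilde L$, an error
$$\Big(\pi\hat F,\ H\mapsto\int\langle\hat F,H\circ\exp V_\infty\rangle\Big).$$
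Its norm is finite, since $[H]$ now controls $\sup|H|$ on the fixed compact manifold. By (6.2), its defect is at most $C\rho+o(1)$ times its norm. Since $\hat\tau(V_\infty)=0$, the values of $dz_{V_\infty}$ are errors of the same form. The iteration above, applied to this linear map, shows that every such error is in its range. So the Cayley operator is onto. ∎

## 7. Manifolds with Full Holonomy.

Recall the decomposition $\Lambda^4=\Lambda^4_1\oplus\Lambda^4_7\oplus\Lambda^4_{27}\oplus\Lambda^4_{35}$ into irreducible summands, of which the first three are self-dual [J₁].

**LEMMA 7.1.** *The Cayley planes span the orthogonal complement of $\Lambda^4_7$.*

**Proof.** The forms that vanish on all Cayley planes make up a sum of some of the four summands. This sum contains $\Lambda^4_7$ and does not contain $\Phi$.

The summand $\Lambda^4_{35}$ is obtained by letting traceless symmetric matrices act on $\Phi$. The value of such a form on a Cayley plane is the trace of the matrix on that plane [HL₂, Thm. 2.3]. So this summand does not occur.

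The form $\operatorname{Re}\Omega$ is self-dual, SU(4)-invariant and orthogonal to $\operatorname{Im}\Omega$. It therefore lies in $\Lambda^4_1\oplus\Lambda^4_{27}$. It equals $1$ on special Lagrangian planes and $0$ on complex planes, so it is not constant on $G(\Phi)$. Hence $\Lambda^4_{27}$ does not occur. ∎

**THEOREM 7.2.** *Let $X$ be a compact 8-manifold with holonomy Spin(7). Let $\mathcal K\subset H_4(X;\mathbf R)$ be the set of classes of smooth, closed, strictly positive currents.*

(a) *$\mathcal K$ is an open convex cone containing the Poincaré dual of $\Phi$. Every rational class in $\mathcal K$ has a multiple represented by a closed, connected, unobstructed, immersed Cayley submanifold.*

(b) *Every class in $H_4(X;\mathbf Q)$ has the form $\frac1m([L]-[L'])$ with $L$ and $L'$ closed immersed Cayley submanifolds.*

(c) *There is a sequence of closed connected immersed Cayley submanifolds whose tangent planes become equidistributed in $G(\Phi)$.*

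**Proof.** The invariant measure on $G(\Phi)$ has as its current a positive multiple of $\Phi$. So $\mathcal K$ is a convex cone containing the dual of $\Phi$.

Since the holonomy is Spin(7), the bundle $\Lambda_7$ has no non-zero parallel section, and harmonic 4-forms have no component in $\Lambda^4_7$ [J₁, §10.6]. By Lemma 7.1, each harmonic form is therefore the current of a smooth signed density on $G(\Phi)$, which can be chosen to depend linearly on the form. A small multiple of such a density can be added to any positive density without destroying positivity. So $\mathcal K$ is open, and (a) follows from Theorem 6.4.

For (b), fix a rational class $\gamma_0\in\mathcal K$. Given a rational class $\gamma$, the class $\gamma+k\gamma_0$ lies in $\mathcal K$ for large $k$. Apply (a) to $\gamma+k\gamma_0$ and to $k\gamma_0$, and repeat components to reach a common multiple $m$.

For (c), the construction above gives positive densities which tend to the invariant one and whose currents are closed with rational classes. Apply Theorem 6.4 to each of them and take a diagonal sequence. ∎

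## Appendix A. The Cayley Operator on a Lawlor Neck.

Let $\mathcal L$ be the Lawlor neck of a pair in a fixed compact set of neck pairs, and let $r$ be the distance to the origin. The surjectivity below is known (cf. [E]). We include the argument in order to have the exact rates.

**LEMMA A.1.** *The operator $D$ on $\mathcal L$ has a right inverse $G$ such that*
$$|F|_{1/2}\le r^{-3}\ \Rightarrow\ |GF|_{3/2}\le Cr^{-2},\qquad|F|_{1/2}\le r^{-5}\ \Rightarrow\ |GF|_{3/2}\le Cr^{-3}.$$

**Proof.** On each end, $D$ differs from the flat Dirac operator by terms of relative size $O(r^{-4})$.

Suppose $V=O(r^{-1})$ and $DV=O(r^{-5})$. Cut $V$ off to one end. By Liouville's theorem, the result is the convolution of the flat fundamental solution, which is $O(|x|^{-3})$, with a function that is $O(r^{-5})$. Hence $V=O(r^{-3})$. The same applies to $D^*$. With the Schauder estimates, this shows that the first implication gives the second.

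The homogeneous solutions of the flat Dirac equation on $\mathbf R^4\setminus\{0\}$ have degree at least $0$ or at most $-3$. By [LM] (see [Ma] for Hölder spaces), $D$ is therefore Fredholm from sections of order $r^{-2}$ to sections of order $r^{-3}$. Its range is the annihilator of the solutions of $D^*h=0$ with $h=O(r^{-1})$. Such solutions are in fact $O(r^{-3})$, and we show that they vanish.

The components of $\tau$ orthogonal to $H$ are forms $\omega\wedge\sigma$, with $\sigma$ in a 6-dimensional space of constant 2-forms. On a special Lagrangian plane this space restricts onto one of the two halves $\Lambda^2_\pm$. The variation of $\omega|_{\mathcal L}$ along $Ja^\sharp$ is $-da$. So $E\cong\mathbf R\oplus\Lambda^2_\pm$ and, up to non-zero constants,
$$D(Ja^\sharp)=(d^*a,\,(da)^\pm).$$
Thus $h=(f,\beta)$ satisfies $df+d^*\beta=0$.

It follows that $f$ is harmonic, and since it decays, $f=0$. Then $\beta$ is closed. Since $\mathcal L\cong S^3\times\mathbf R$, we can write $\beta=d\alpha$ with $\alpha=O(r^{-2})$. Stokes' Theorem gives $\int|\beta|^2=\pm\int\beta\wedge\beta=0$.

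So $D$ is onto. Bounded right inverses persist under small changes of the neck, so $C$ is uniform on the compact family. ∎

## References

[BI] D. Burago and S. Ivanov, *On asymptotic volume of Finsler tori, minimal surfaces in normed spaces, and symplectic filling volume*, Ann. of Math. **156** (2002), 891–914; and *Gaussian images of surfaces and ellipticity of surface area functionals*, Geom. Funct. Anal. **14** (2004), 469–490.

[Bu] A. Butscher, *Regularizing a singular special Lagrangian variety*, Comm. Anal. Geom. **12** (2004), 733–791.

[Da] B. Dacorogna, Direct Methods in the Calculus of Variations, 2nd ed., Springer, 2008.

[DLY] A. De Rosa, Y. Lei and R. Young, *Construction of fillings with prescribed Gaussian image and applications*, arXiv preprint, 2024.

[E] G. Englebert, *Conically singular Cayley submanifolds I: Deformations; II: Desingularisations; III: Fibrations*, arXiv preprints, 2023–2024.

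[EM] Y. Eliashberg and N. Mishachev, *Wrinkled embeddings*, Contemp. Math. **498** (2009), 207–232.

[Fe] H. Federer, *Real flat chains, cochains and variational problems*, Indiana Univ. Math. J. **24** (1974), 351–407.

[Fz] M. Fernández, *A classification of Riemannian manifolds with structure group Spin(7)*, Ann. Mat. Pura Appl. **143** (1986), 101–122.

[GHS] T. Graber, J. Harris and J. Starr, *Families of rationally connected varieties*, J. Amer. Math. Soc. **16** (2003), 57–67.

[HL₁] F. R. Harvey and H. B. Lawson, Jr., *Calibrated geometries*, Acta Math. **148** (1982), 47–157.

[HL₂] F. R. Harvey and H. B. Lawson, Jr., *An introduction to potential theory in calibrated geometry*, Amer. J. Math. **131** (2009), 893–944.

[HL₃] F. R. Harvey and H. B. Lawson, Jr., *Duality of positive currents and plurisubharmonic functions in calibrated geometry*, Amer. J. Math. **131** (2009), 1211–1239.

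[HLW] S. Hoory, N. Linial and A. Wigderson, *Expander graphs and their applications*, Bull. Amer. Math. Soc. **43** (2006), 439–561.

[Hx] P. E. Haxell, *A note on vertex list colouring*, Combin. Probab. Comput. **10** (2001), 345–347.

[J₁] D. D. Joyce, Compact Manifolds with Special Holonomy, Oxford University Press, 2000.

[J₂] D. D. Joyce, *Special Lagrangian submanifolds with isolated conical singularities. V. Survey and applications*, J. Differential Geom. **63** (2003), 279–347.

[La] G. Lawlor, *The angle criterion*, Invent. Math. **95** (1989), 437–446.

[Le] Y.-I. Lee, *Embedded special Lagrangian submanifolds in Calabi–Yau manifolds*, Comm. Anal. Geom. **11** (2003), 391–423.

[LM] R. Lockhart and R. McOwen, *Elliptic differential operators on noncompact manifolds*, Ann. Scuola Norm. Sup. Pisa **12** (1985), 409–447.

[Ma] S. P. Marshall, Deformations of Special Lagrangian Submanifolds, D.Phil. thesis, Oxford, 2002.

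[Mc] R. C. McLean, *Deformations of calibrated submanifolds*, Comm. Anal. Geom. **6** (1998), 705–747.

[RW] B. Roth and W. Whiteley, *Tensegrity frameworks*, Trans. Amer. Math. Soc. **265** (1981), 419–446.

[S] D. Sullivan, *Cycles for the dynamical study of foliated manifolds and complex manifolds*, Invent. Math. **36** (1976), 225–255.

[T] C. H. Taubes, *The existence of anti-self-dual conformal structures*, J. Differential Geom. **36** (1992), 163–253.
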